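\documentclass[10pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ll}{\mathbf L}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Oo}{\mathcal O}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{The rational cohomology of $\Mb_g$ up to genus ten}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
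We prove that the rational cohomology of the moduli space $\Mb_g$ of stable curves is of Tate type for all $g\le10$. For $1\le g\le8$, we prove that the same holds for $\Mb_{g,n}$ if and only if $2g+3n\le33$.
\end{abstract}

\tableofcontents

\section{Introduction and results}

In this paper we show that the cohomology of $\Mb_g$ is of Tate type for every $g\le10$. For $g\le 8$ we find all $n$ for which this is true of $\Mb_{g,n}$.

Here \emph{Tate type} means that $h^{p,q}=0$ for $p\ne q$. Equivalently, the Hodge Euler characteristic $\mathbf e(\Mb_{g,n})$ is a polynomial in the class $\Ll$ of $\Q(-1)$. Bergstr\"om and Tommasi \cite{BT} proved that
$$\mathbf e(\Mb_4)=\Ll^9+4\Ll^8+13\Ll^7+32\Ll^6+50\Ll^5+50\Ll^4+32\Ll^3+13\Ll^2+4\Ll+1 .$$
Bergstr\"om, Faber and Payne \cite{BFP} extended this to $\Mb_{4,n}$ with $n\le3$. Canning and Larson \cite{CL} showed that the cohomology is tautological for $g\ge3$ and $2g+n\le14$. Canning, Larson, Payne and Willwacher \cite[Section 3]{CLPW} obtained Tate type for $3g+2n\le24$, and hence for $\Mb_g$ with $g\le 8$. Most recently, Bergstr\"om, Canning, Petersen and Schmitt \cite{BCPS} computed the polynomials for $\Mb_{4,n}$ ($n\le7$), $\Mb_{5,n}$ ($n\le3$) and $\Mb_{6,n}$ ($n\le1$).

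For $g\ge9$ the number of points of $\M_g$ over $\F_q$ is not a polynomial in $q$ \cite[Theorem 1.1]{CLPW}. So beyond genus 8 one cannot proceed by showing that all the topological strata have polynomial counts. The compactification nevertheless keeps this property.

\begin{theorem}\label{main}
For $g\le10$ the cohomology of $\Mb_g$ is of Tate type. Thus the odd cohomology vanishes and, for every prime power $q$,
$$\mathbf e(\Mb_g)=\sum_i b_{2i}(\Mb_g)\,\Ll^i,\qquad \#\Mb_g(\F_q)=\sum_i b_{2i}(\Mb_g)\,q^i .$$
The same holds for $\Mb_{9,1}$ and $\Mb_{9,2}$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $1\le g\le8$ and $2g+n\geq 3$. The following are equivalent:
\begin{enumerate}
\item the cohomology of $\Mb_{g,n}$ is of Tate type;
\item $\#\Mb_{g,n}(\F_q)$ is a polynomial in $q$;
\item $\Mb_{g,n}$ has no odd cohomology;
\item $2g+3n\le33$.
\end{enumerate}
\end{theorem}

For $g\le3$ this was known (see \cite{BCPS,CLPW}). The table gives the largest $n$ for which Tate type is proved.
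$$\begin{array}{l|cccccccccc}
g&1&2&3&4&5&6&7&8&9&10\\\hline
\text{in the papers cited above}&10&9&9&7&4&3&1&0&-&-\\
\text{here}&10&9&9&8&7&7&6&5&2&0
\end{array}$$
The necessity of the inequality holds in all positive genera.

\begin{theorem}\label{odd}
If $g\ge1$ and $2g+3n\ge34$, then $\Mb_{g,n}$ has non-zero odd cohomology.
\end{theorem}

The classes in Theorem~\ref{odd} are variants of those of Pikaart \cite{Pi} and of Canning, Larson and Payne \cite[Theorem 1.5]{CLP1}. The statement may overlap with the further non-vanishing results referred to in \cite[Section 1.2]{BCPS}; we include it for the sake of Theorem~\ref{sharp}. We do not reach a full classification: for $n=0$ our results leave the genera $11\le g\le16$ undecided. We also do not compute the new polynomials, or prove that the cohomology is tautological.

The proof uses the open substack $\I_{g,n}\subset\Mb_{g,n}$ of irreducible curves in place of $\M_{g,n}$. As in \cite{CLP2}, only the lowest weight part of the homology of a stratum matters. We measure its distance from Tate type by the \emph{level}, defined below.

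\begin{theorem}\label{irr}
The stack $\I_{g,n}$ has level $0$ if $g\le4$ and $n\le10$, if $5\le g\le8$ and $2g+n\le21$, and if $g=9$ and $n\le2$.
\end{theorem}

\begin{theorem}\label{ten}
The stack $\I_{10,0}$ has level at most $3$.
\end{theorem}

The bound 3 is enough, because a theorem of Fontaine excludes non-Tate cohomology of level at most 3 on a stack that is smooth and proper over $\Z$.

We stratify by special linear series, following Canning and Larson \cite{CL2,CL}, and treat the strata by two methods. The first is a form of the Cayley trick. It applies to linear sections of homogeneous varieties, also when the marked points impose dependent conditions. (Dependent points on smooth curves of genus 5 were studied by other means in \cite{Liu}.) The second goes back to Severi's use of plane models: a curve is placed on a rational surface, where it moves in a linear system. For the general curve of genus 10 the dimension of this system can jump, and we control the jumps with the syzygies of the adjoint ideal.

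The paper is organized as follows. In Section~\ref{strat} we deduce Theorems~\ref{main} and~\ref{sharp} from Theorems~\ref{irr} and~\ref{ten}, and prove Theorem~\ref{odd}. Section~\ref{levels} contains the formal properties of the level and the use of Fontaine's theorem. The two methods are presented in Sections~\ref{sections} and~\ref{surfaces}, where Theorem~\ref{irr} is proved. Section~\ref{nonics} proves Theorem~\ref{ten}.

\subsection*{Notation}
Homology and cohomology have rational coefficients. Outside Section~\ref{galois}, stacks are quotients of complex algebraic spaces of finite type by linear algebraic groups, and strata are taken reduced. The (equivariant) Borel--Moore homology $\bar H_k(Y)$ has weights $\ge-k$, and we put
$$P_k(Y)=W_{-k}\bar H_k(Y).$$
The \emph{level} $\lev(Y)$ is the supremum of $|p-q|$ over the Hodge types $(p,q)$ in all the $P_k(Y)$. If $Y$ is a smooth Deligne--Mumford stack, Poincar\'e duality identifies these groups with Tate twists of the groups $P^j(Y)=W_jH^j(Y)$. The latter are the images of the cohomology of any smooth compactification. A $g^r_d$ is allowed to have base points, and $\Sigma_e$ denotes a Hirzebruch surface.

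\section{The stratification by irreducible components}\label{strat}

\subsection{Cohomology in low degree}
We use the following known results.

\begin{theorem}\label{low}
The following hold for all $g$ and $n$.
\begin{enumerate}
\item $H^k(\Mb_{g,n})=0$ for odd $k\le9$, and $H^2(\Mb_{g,n})$ is spanned by $\kappa_1$, the $\psi_i$ and the boundary divisors \cite{AC,BFP}.
\item $H^k(\Mb_{g,n})$ is of Tate type for even $k\le14$ \cite{CLP2}.
\item $H^{11}(\Mb_{g,n})=0$ unless $g=1$ and $n\ge11$. The symmetric group acts by the sign on $H^{11}(\Mb_{1,11})$, which has Hodge types $(11,0)$ and $(0,11)$. The group $H^{11}(\Mb_{1,n})$ is spanned by classes $\omega_J$ pulled back from $\Mb_{1,J}$, where $J$ runs over the sets of $11$ markings \cite{CLP1}.
\item $H^{13}(\Mb_{g,n})$ is spanned by push-forwards from divisors of reducible curves \cite[Theorem 1.7]{CLPW}.
\end{enumerate}
\end{theorem}

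\begin{corollary}\label{lowI}
If $k\le14$, then $P^k(\I_{g,n})$ is of Tate type unless $k=11$, $g=1$ and $n\ge11$. Moreover $\lev(\I_{g,n})=0$ for $g\le2$ and $n\le10$.
\end{corollary}

\begin{proof}
The first claim follows by restriction. In the second, the dimension is at most 13, so for $k\ge15$ the group $H^k(\Mb_{g,n})$ is dual to one of degree at most 11.
\end{proof}

\subsection{The main theorems}
The number of irreducible components of a stable curve is upper semicontinuous. Where it is constant, the graph obtained by contracting all loops of the dual graph is locally constant. Hence $\Mb_{g,n}$ has a stratification indexed by the stable graphs $\Gamma$ without loops, with strata $\prod_v\I_{g_v,n_v}/\Aut\Gamma$. The codimension is the number $e$ of edges. By Lemma~\ref{rules}(1) below, $H^k(\Mb_{g,n})$ has a filtration whose graded pieces are quotients of
\begin{equation}\label{pieces}
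\Bigl(\ \bigoplus_{\sum k_v=k-2e}\ \bigotimes_v P^{k_v}(\I_{g_v,n_v})\Bigr)^{\Aut\Gamma}(-e).
\end{equation}
The use of graph automorphisms to remove the classes $\omega_J$ in the next proof comes from \cite{PW,CLPW}.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{sharp}]
A polynomial count implies the vanishing of odd cohomology \cite{BE}, and pull-back along a forgetful map is injective. In view of Theorem~\ref{odd} and Proposition~\ref{fontaine}, it therefore suffices to prove $\lev(\Mb_{g,n})\le3$ for
$$(g,n)=(1,10),(2,9),(3,9),(4,8),(5,7),(6,7),(7,6),(8,5),(9,2),(10,0).$$
By Poincar\'e duality we need only consider \eqref{pieces} for $k\le3g-3+n$.

Every vertex satisfies $g_v\le g$ and $2g_v+n_v\le2g+n$. If all $n_v\le10$, then \eqref{pieces} is of Tate type by Theorem~\ref{irr}, except for the stratum $\I_{10,0}$, which is covered by Theorem~\ref{ten}.

Suppose that some $n_v\ge11$, and put $m=11-n$. There are no loops, so $e\ge m$ and
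$$\textstyle\sum k_v\le 3(g+n)-25-2(e-m)\le14 .$$
By Corollary~\ref{lowI}, the non-Tate part of \eqref{pieces} is spanned by the averages over $\Aut\Gamma$ of classes $\omega_J\otimes\alpha$. Here $J$ is a set of 11 half-edges or legs at a vertex $v$ of genus 1, and $\alpha$ is a class of even degree on the other vertices. Moreover
\begin{equation}\label{excess}
2(e-m)+\deg\alpha\le3(g+n-12)\le 3 .
\end{equation}
This is impossible if $g+n\le11$. In the other cases, assume that the average is non-zero, so that no automorphism changes the sign of $\omega_J\otimes\alpha$.

Call an edge \emph{marked} if one of its halves is in $J$. There are at least $m$ marked edges, and if there are exactly $m$, then all legs are in $J$. A \emph{plain tail} is a vertex of valence one, attached by a marked edge, on which $\alpha$ has degree 0. Since $\omega_J$ is alternating, plain tails have distinct positive genera. For the same reason a vertex other than $v$ on which $\alpha$ has degree 0 meets at most one marked edge. By \eqref{excess} there are three cases.

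\emph{Case $e=m$, $\deg\alpha=0$.} There are $m$ plain tails, so $g-1\ge\binom{m+1}2$.

\emph{Case $e=m$, $\deg\alpha=2$.} We may take $\alpha$ to be $\kappa_1$, $\delta_{\mathrm{irr}}$ or $\psi_i$ at one vertex $w$. No transposition of two edges at $w$ may fix $\alpha$, and $\psi_1=\psi_2$ on $\Mb_{1,2}$. So $w$ has valence 1, or it has valence 2 and genus at least 2. Thus $g-1\ge\binom m2$ or $g-1\ge\binom{m-1}2+3$.

\emph{Case $e=m+1$, $\deg\alpha=0$.} If all edges are marked, only one leg is outside $J$, and there are at least $m$ plain tails. Otherwise all legs are at $v$ and one edge is unmarked. There are then at least $m-1$ plain tails, unless this edge joins the far ends of two marked edges. In that event both ends have valence 2, hence positive genus, and they lie on a cycle. Again $g-1\ge\binom m2$ or $g-1\ge\binom{m-1}2+3$.

For $(3,9)$, $(4,8)$ and $(5,7)$ only the first case occurs, and it contradicts $g-1=m\ge2$. For $(6,7)$, $(7,6)$ and $(8,5)$ we have $g-1=m+1$ with $m\ge4$, which contradicts all three.
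\end{proof}

\subsection{Odd classes}

\begin{proof}[Proof of Theorem~\ref{odd}]
The case $g=1$ follows from Theorem~\ref{low}. For $g\ge2$ we may assume $n\le10$, by pulling back. With $m=11-n$, the hypothesis reads $2g\ge3m+1$.

Let $\Gamma$ have a central vertex of genus 1 that carries all the legs, and $s$ vertices of genus 2, each joined to it by two edges. If $m=2s+1$, attach also a tail of genus $g-1-3s\ge1$. If $m=2s+2$, attach two tails, of genera $1$ and $g-2-3s\ge2$. The central vertex has valence 11. Let $\xi$ be the gluing map of $\Gamma$ and let $0\neq\omega\in H^{11,0}(\Mb_{1,11})$.

Let $a$ be the product of $\omega$ with $\psi_1-\psi_2$ on each factor $\Mb_{2,2}$. Let $b$ be the product of $\bar\omega$ with $\psi_1^2-\psi_2^2$ on each $\Mb_{2,2}$ and $\psi^{3h-3}$ on each tail $\Mb_{h,1}$. Both classes are invariant under $\Aut\Gamma$.

By \cite[Appendix A]{GP}, $\int\xi_*a\cdot\xi_*b$ is a sum over graphs with two contractions onto $\Gamma$ such that each edge survives in at least one of them. The class $\omega$ vanishes on all boundary strata, so in a non-zero term both central vertices are undegenerate. They coincide, for otherwise each would carry a class of odd degree. The graph is therefore $\Gamma$ itself. Including the excess factor, we find
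$$\int\xi_*a\cdot\xi_*b=\pm|\Aut\Gamma|\ c^s\int_{\Mb_{1,11}}\omega\bar\omega\ \prod_{\text{tails}}\int_{\Mb_{h,1}}\psi^{3h-2},$$
where
$$c=\int_{\Mb_{2,2}}(\psi_1-\psi_2)(\psi_1^2-\psi_2^2)\psi_1\psi_2=2\Bigl(\frac1{384}-\frac{29}{5760}\Bigr)\ne0 .$$
Since $\int\psi^{3h-2}=1/(24^hh!)$, the odd class $\xi_*a$ is non-zero.
\end{proof}

\section{From levels to point counts}\label{levels}

\subsection{Formal properties}
The following standard rules are the Hodge-theoretic counterparts of those in \cite[Section 3]{CL}. We use them throughout, mostly without comment. Note that they give no bound for a closed substack.

\begin{lemma}\label{rules}
\begin{enumerate}
\item If $Z\subset Y$ is closed with complement $U$, then $P_k(Z)\to P_k(Y)\to P_k(U)\to0$ is exact. Hence $\lev U\le\lev Y\le\max(\lev Z,\lev U)$.
\item If $Y'\to Y$ is proper and surjective, then $\lev Y\le\lev Y'$.
\item If $Y'\to Y$ is an affine bundle, a Grassmann bundle, or a torsor under a connected linear group, then $\lev Y'=\lev Y$. Hence $\lev[W/G]\le\lev W$ for every linear group $G$.
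\item $\lev(Y\times Y')\le\lev Y+\lev Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply $W_{-k}$ to the localization sequence. By (1), part (2) reduces to complete varieties, where it follows from \cite[8.2.5]{De}. Part (4) is the K\"unneth formula. In (3), homotopy invariance and the Leray--Hirsch theorem give the first two cases, and they reduce the third to a $\C^*$-torsor. Then $P_*(Y')$ is, up to a twist, the cokernel of the first Chern class acting on $P_*(Y)$. We conclude by descending induction on the degree.
\end{proof}

\subsection{Stacks with few moduli}
By Rosenlicht's theorem, a $G$-variety $W$ has a finite invariant stratification whose strata admit geometric quotients. We say that $[W/G]$ has \emph{at most $\mu$ moduli} if these quotients have dimension at most $\mu$. A \emph{family of vector spaces} is a morphism that is a vector bundle over each stratum of some stratification of the base.

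\begin{lemma}\label{few}
A family of vector spaces over a stack with at most $\mu$ moduli has level at most $\mu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{rules} it suffices to bound $\lev W$ when $f\colon W\to S$ is a geometric quotient with $\dim S\le\mu$. After stratifying further, $S$ is smooth and the $R^if_!\Q$ are admissible variations of mixed Hodge structure. The fibres are homogeneous spaces of a linear group, so all their Hodge types are of the form $(p,p)$ (compare \cite[9.1]{De}). The weight graded pieces therefore have finite monodromy, and on a finite cover $S'$ of $S$ they are constant of Tate type. The Hodge types of $H^*_c(S')$ lie in $[0,\mu]^2$. The Leray spectral sequence now gives the claim.
\end{proof}

\subsection{The Galois action}\label{galois}
Fontaine \cite[Th\'eor\`eme 2]{Fo} proved the following. Let $V$ be a $7$-adic representation of $\mathrm{Gal}(\bar\Q/\Q)$ that is unramified outside 7 and crystalline at 7, with Hodge--Tate weights in $[0,3]$. Then $V$ is an iterated extension of powers of the cyclotomic character.

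\begin{proposition}\label{fontaine}
If $\lev(\Mb_{g,n})\le3$, then the cohomology of $\Mb_{g,n}$ is of Tate type, and $\#\Mb_{g,n}(\F_q)=\sum b_{2i}q^i$ for all $q$.
\end{proposition}

\begin{proof}
The stack is smooth and proper over $\Z$. So its $7$-adic cohomology $V$ in degree $k$ is unramified outside 7 and pure of weight $k$ \cite{BE}, and it is crystalline at 7 \cite{GKP}. By the comparison theorem its Hodge--Tate weights are given by the Hodge numbers, so they lie in an interval of length 3. Fontaine's theorem applies to a twist of $V$. By purity, $V=0$ if $k$ is odd, and all constituents of $V$ are $\Q_7(-k/2)$ if $k$ is even. This determines the Hodge numbers, and the point counts in characteristic different from 7. Characteristic 7 follows from \cite[Theorem 2.1]{BE}.
\end{proof}

\section{Linear sections of homogeneous varieties}\label{sections}

\subsection{Dependent points}
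Let $X\subset\Pp(V^*)$ be one of the following varieties, homogeneous under a group $G$. Its one-dimensional linear sections are curves of genus $g$.
$$\begin{array}{c|cccc}
X&v_2(\Pp^4)&OG(5,10)&G(2,6)&LG(3,6)\\\hline
g&5&7&8&9\\
r_0&1&2&1&0
\end{array}$$
Let $X^n_r\subset X^n$ be the locus of $n$-tuples that impose exactly $n-r$ conditions on $V$.

\begin{proposition}\label{cayley}
If $r\le r_0$, then $X^n_r$ has level $0$ for every $n$.
\end{proposition}

\begin{proof}
The locus $X^n_0$ is open in $X^n$, so let $r\ge1$. Let $B\to X^n$ be the vector bundle of tuples $(c_{ij})_{i\le n,\,j\le r}$, where $c_{ij}\in V^*$ lies on the line $p_i$. Let $B'=X^n\times V^r$. Consider
$$Z=\Bigl\{\textstyle\sum_ic_{ij}=0\text{ for all }j\Bigr\}\subset B,\qquad Z'=\{f_j(p_i)=0\text{ for all }i,j\}\subset B'.$$
The hypersurface $\sum_{i,j}f_j(c_{ij})=1$ in $B\times_{X^n}B'$ is an affine bundle over both $B\setminus Z$ and $B'\setminus Z'$. The cohomology of $B$ and $B'$ is of Tate type. So the localization sequences identify the parts of $\bar H_*(Z)$ and $\bar H_*(Z')$ with $p\ne q$, up to a shift by some $2a$ and the corresponding twist by $a$. Hence $\lev Z=\lev Z'$. The bases of the space of linear relations among the $p_i$ form a $\GL_r$-torsor over $X^n_r$, and this torsor is open in $Z$. It remains to show that $\lev Z'=0$.

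The group $G\times\GL_r$ has finitely many orbits on $V^r$. This is clear for quadratic and alternating forms. Pairs of half-spinors form the degree one part of a $\Z$-grading of $E_7$, so there it follows from \cite{Vi}. The fibre of $Z'$ over $f\in V^r$ is the $n$-th power of the linear section $X_f$. So it suffices to prove $\lev X_f=0$ for every $f$.

This holds for quadrics. If $X=G(2,6)$, then $X_f$ is the variety of isotropic planes of an alternating form. The variety of such planes together with a line in them is a projective bundle over $\Pp(\ker f)$ and over its complement, so $\lev X_f=0$.

For the spinor variety, $\Pp(V)$ consists of two orbits. The closed one is again a spinor variety and has codimension 5, so both are simply connected. Over the closed orbit the hyperplane sections are Schubert varieties. Over the open orbit they are smooth, and by the invariant cycle theorem their cohomology comes from the universal hyperplane section, a projective bundle over $X$. So on each orbit the cohomology of the hyperplane sections is constant and of Tate type. Now let $f$ span a line $\lambda\subset\Pp(V)$, and let $\mathcal X\subset X\times\lambda$ be the family of hyperplane sections. By the Leray spectral sequence, $\mathcal X$ has only Hodge types $(p,p)$. Its complement is an $\mathbf A^1$-bundle over $X\setminus X_f$. Hence $X_f$ has only types $(p,p)$ as well.
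\end{proof}

\subsection{Curves of genus five, seven, eight and nine}
Mukai \cite{Mu7,Mu8,Mu9} proved that a smooth curve of genus 7, 8 or 9 is a transversal linear section of $X$ if and only if it has no $g^1_4$, $g^2_7$ or $g^1_5$, respectively. The section is unique up to $G$. The resulting map from the quotient stack of smooth sections to this open part of $\M_g$ is an isomorphism on coarse spaces (see also \cite{CL2,CLP2}). We call its image the \emph{Mukai locus}.

\begin{corollary}\label{mukai}
The Mukai loci in $\M_{7,n}$ $(n\le7)$, $\M_{8,n}$ $(n\le5)$ and $\M_{9,n}$ $(n\le2)$ have level $0$. So does the locus of complete intersections of three quadrics in $\I_{5,n}$ $(n\le11)$.
\end{corollary}

\begin{proof}
Stratify the variety of pointed linear sections by $r$. Each stratum is open in a Grassmann bundle over $X^n_r$, so it suffices to check that $r\le r_0$. Let $D$ be the sum of the marked points. In the Mukai loci $r=h^0(D)-1$. The bound holds because our curves of genus 7, 8 and 9 have no $g^3_7$, $g^2_5$ and $g^1_2$, respectively.

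In genus 5 we have $r=h^1(2K_C-D)=h^0(D-K_C)$, and $D-K_C$ has degree at most 3. If $r\ge2$, then by Riemann--Roch $C$ has a collinear subscheme of length 3. This is impossible on an integral complete intersection of quadrics.
\end{proof}

\section{Curves on surfaces}\label{surfaces}

\subsection{The method}
Let $S$ be a smooth rational surface or a quadric cone. Let $C\subset S$ be an integral Cartier divisor, and $D$ a set of $n$ smooth points of $C$. The sequence $0\to\Oo_S\to I_D(C)\to\Oo_C(C-D)\to0$ gives $H^2(I_D(C))=0$ and
\begin{equation}\label{h1}
H^1(S,I_D(C))\cong H^0(C,K_S|_C+D)^* .
\end{equation}
Where this group vanishes, the pointed curves in the linear system form an open subset of a projective bundle over an open subset of $S^n$. This proves the following.

\begin{lemma}\label{fixed}
If $-K_S\cdot L>n$, the variety of integral curves in $|L|$ with $n$ distinct smooth marked points has level $0$.
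\end{lemma}

We next let the surface vary. Let $\N$ be the space of maps $C\to\Pp^2$ from smooth $n$-pointed curves of genus $g$ that are birational onto a curve of degree $d$. Let $\mathbf m=(m_1\ge\dots\ge m_r\ge2)$ list the multiplicities of the singular points of the image, including infinitely near ones. Blowing these points up embeds $C$ in a surface $S$. Write $H$ for the class of a line and $E_i$ for the total exceptional classes. The genus formula gives
\begin{equation}\label{degree}
-K_S\cdot C=2g-2-d(d-6)+\sum m_i(m_i-2).
\end{equation}

\begin{lemma}\label{plane}
The loci $\N(\mathbf m)$ of maps with given $\mathbf m$ stratify $\N$. The open part of $\N(\mathbf m)$ on which $H^0(C,K_S|_C+D)=0$ has level $0$.
\end{lemma}

\begin{proof}
Let $B_r$ be the variety of sequences of $r$ point blow-ups of $\Pp^2$ \cite{Kl}. It is a tower of smooth projective families of rational surfaces, whose cohomology is generated by the global classes $H$ and $E_i$. By Leray--Hirsch, $B_r$ and all fibre powers of its universal surface have level 0.

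Consider the closed subset of $\N\times B_r$ on which the total transform of the image curve minus $\sum m_iE_i$ is effective. Take a point of this set. If the multiplicity of the strict transform at the $i$-th centre is $m_i$ for all $i$, the map lies in $\N(\mathbf m)$ and this divisor is $C$. Otherwise the first multiplicity that differs is larger than $m_i$, and the list of the map is lexicographically larger than $\mathbf m$. It follows that the union of the $\N(\mathbf m')$ with $\mathbf m'\ge\mathbf m$ is closed. It also follows that $\N(\mathbf m)$ is the image of a proper map from the variety $\widetilde\N(\mathbf m)$ of smooth connected pointed curves of class $dH-\sum m_iE_i$ on the surfaces of $B_r$. Now apply \eqref{h1} over the $n$-th fibre power of the universal surface.
\end{proof}

\subsection{Coverings of low degree}

\begin{lemma}\label{covers}
The following loci have level $0$:
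\begin{enumerate}
\item the double covers of $\Pp^1$ in $\I_{g,n}$, for $g\geq2$ and $n\le2g+5$;
\item the curves of gonality $3$ in $\M_{g,n}$, for $g\ge5$ and $n\le g+7$;
\item the curves of gonality $4$ in $\M_{g,n}$, for $n\le2$;
\item the bielliptic curves in $\M_{g,n}$, for $g\ge6$ and $n\le9$;
\item the double covers of curves of genus $3$ in $\M_{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2) (compare \cite{CL}). The curve lies on $\Sigma_{g+1}$, respectively on its scroll $\Sigma_e$, uniquely up to automorphisms of the surface. We have $-K\cdot C=2g+6$, respectively $g+8$. Stratify by $e$ and use Lemma~\ref{fixed}.

(3) The stack of quadruple covers of $\Pp^1$, modulo $\PGL_2$, is proper over this locus. By \cite{CE}, such a cover is cut out in $\Pp(\mathcal E)$ by a section of $\mathcal F^\vee\otimes\Sym^2\mathcal E$, where $\mathcal E$ and $\mathcal F$ have ranks 3 and 2. Fix their splitting types. The stratum is then a quotient of an open subset of a family of vector spaces over $\Pp(\mathcal E)^n$. By Lemma~\ref{few} it suffices that the automorphism group of the pair $(\Pp^1,\mathcal E)$ have finitely many orbits on $\Pp(\mathcal E)^2$.

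For two points in one fibre, this holds because a Borel subgroup of $\GL_3$ has finitely many orbits on $\Pp^2\times\Pp^2$. Two distinct fibres can be moved to $0$ and $\infty$. The unipotent radical of $\Aut\mathcal E$ acts on them independently, and moves each point into an isotypic summand of $\mathcal E$. The Levi factor has finitely many orbits on such pairs.

(4) The stack of curves with an involution is finite over $\M_g$. A bielliptic curve $\pi\colon C\to E$ lies in the total space of a line bundle $N$ of degree $g-1$ on $E$. It has an equation $y^2+s_1y+s_2=0$ with $s_i\in H^0(N^i)$, which is unique up to translating $y$ by $H^0(N)$. We have $H^0(N)y\oplus H^0(N^2)=H^0(C,\pi^*N^2)$, and $n\le2g-3$ points of $C$ impose independent conditions on this space. So the pointed curves with an equation form an open part of an affine bundle over an open part of the $n$-th fibre power of the total space of $N$. After a finite cover, $N$ is a multiple of an origin on $E$. We are reduced to the $n$-th power of the universal elliptic curve. By the Eichler--Shimura isomorphism it has level 0 for $n\le9$, since there is no cusp form of weight below 12.

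(5) The cover is given by a line bundle $N$ of degree 5 on a curve of genus 3 and a section of $N^2$. The spaces $H^0(N^2)$ and $H^0(N)$ form vector bundles over the stack of such $N$. The complement of the zero section in the latter is the fifth symmetric power of the universal curve. It has level 0 because $\M_{3,j}$ has level 0 for $j\le5$, by (1) and Lemma~\ref{fixed} for plane quartics. Now apply Lemma~\ref{rules}.
\end{proof}

\subsection{Irreducible curves of genus at most five}

\begin{proposition}\label{five}
For $3\le g\le5$ and $n\le11$, the stack $\I_{g,n}$ has level $0$.
\end{proposition}

\begin{proof}
An integral nodal curve is either a double cover of $\Pp^1$ or is embedded by its canonical system \cite{Ha}. The first condition is closed and is covered by Lemma~\ref{covers}(1). A canonical curve of genus 3 is a plane quartic. One of genus 4 is a cubic section of a unique quadric, of rank 3 or 4. In these cases Lemma~\ref{fixed} applies with $-K_S\cdot L=12$.

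A canonical curve $C$ of genus 5 lies on at least three independent quadrics. Two of them meet in a surface, and a component containing $C$ has degree 4 or 3. If the degree is 4, a third quadric cuts out $C$. This is the open locus of Corollary~\ref{mukai}. If the degree is 3, the surface is the intersection of all quadrics through $C$. It is either the scroll $\Sigma_1$ or the cone over a twisted cubic. On the scroll $C$ has class $5H-2E$, and Lemma~\ref{fixed} applies with $-K_S\cdot L=13$.

On the cone, let $\mu\le2$ be the multiplicity of $C$ at the vertex, and $c$ the degree of its strict transform over the twisted cubic. Then $3c+\mu=8$, so $c=\mu=2$. Thus $C$ lies in the image of the hyperelliptic locus of $\I_{4,n+2}$ under the finite gluing map. This image is closed, and it has level 0 by Lemma~\ref{covers}(1), because $n+2\le13$.
\end{proof}

\subsection{Curves of genus six to nine}
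Let $\mathcal W_d\subset\M_{g,n}$ be the closed locus of curves with a $g^2_d$. We will use Berzolari's formula \cite[Chapter VIII, Section 4]{ACGH}: the virtual number of effective divisors of degree 3 that impose at most two conditions on a $g^4_e$ is $\binom{e-2}3-g(e-4)$. If this number is non-zero, such a divisor exists.

\begin{proposition}\label{smooth}
The stack $\M_{g,n}$ has level $0$ if $6\le g\le8$ and $2g+n\le21$, and if $g=9$ and $n\le2$. The locus $\mathcal W_8\subset\M_{10}$ has level $0$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the locus of hyperelliptic, trigonal and bielliptic curves. For $g\ge9$ add the tetragonal curves, and for $g=10$ add the double covers of curves of genus 3. It is closed, and has level 0 by Lemma~\ref{covers}. For $g=10$ it is contained in $\mathcal W_8$.

Let $d_0=6,6,7,7,8$ for $g=6,7,8,9,10$, and let $d\le d_0$. On a curve outside $\mathcal W_{d-1}\cup\mathcal S$, every $g^2_d$ is free of base points. It defines a birational map, since covers of conics, cubics and quartics in this range lie in $\mathcal S$. So an open substack of $[\N/\PGL_3]$ maps properly onto $\mathcal W_d\setminus(\mathcal W_{d-1}\cup\mathcal S)$. By \eqref{degree}, $-K_S\cdot C$ is at least $10,12,7,9,2$ in the five genera, which exceeds $n$. By Lemma~\ref{plane}, $\mathcal W_{d_0}\cup\mathcal S$ has level 0. This settles $g=10$. It also settles $g=6$, where every curve has a $g^2_6$, and $g=8$, by Corollary~\ref{mukai}.

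For $g=7$ or $9$ let $d=d_0+1$. Outside $\mathcal W_{d_0}\cup\mathcal S$, consider the $g^2_d$'s whose map has a fibre of length at least 3. This is a closed condition. These maps are birational: for $d=7$ because 7 is prime, and for $d=8$ because otherwise the fibre would have length at least 4 and give a $g^1_4$. So they form an open part of the union of the $\N(\mathbf m)$ with $m_1\ge3$. By \eqref{degree}, $-K_S\cdot C\ge8$ for $g=7$ and $-K_S\cdot C\ge3$ for $g=9$. Hence the curves with such a series form a closed locus of level 0.

We claim that its complement lies in the Mukai locus. Let $A$ be a pencil of degree $d-3$. We need an effective divisor $T$ of degree 3 with $h^0(A+T)\ge3$. If $g=7$, then $K_C-2A$ is effective of degree 4. Write it as $T+p$; then $A+T=K_C-A-p$ has at least three sections. If $g=9$, Berzolari's number for the $g^4_{11}$ given by $K_C-A$ is 21. So $h^0(A+T)=h^0(K_C-A-T)\ge3$ for some $T$. Corollary~\ref{mukai} completes the proof.
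\end{proof}

\begin{proof}[Proof of Theorem~\ref{irr}]
For $g\le5$, use Corollary~\ref{lowI} and Proposition~\ref{five}. For $g\ge6$, the complement of $\M_{g,n}$ in $\I_{g,n}$ is the image of the finite gluing map from $\I_{g-1,n+2}$. The result follows from Proposition~\ref{smooth} by induction on $g$.
\end{proof}

\section{Plane curves of degree nine}\label{nonics}

The complement of $\M_{10}$ in $\I_{10,0}$ is a finite image of $\I_{9,2}$. By Theorem~\ref{irr} and Proposition~\ref{smooth}, Theorem~\ref{ten} will follow once we show that $\mathcal U=\M_{10}\setminus\mathcal W_8$ has level at most 3.

\subsection{The strata}\label{nstrata}
On a curve in $\mathcal U$, every $g^2_9$ is complete and free of base points. Let $Y$ be the stack of pairs $(C,B)$ in which $C\in\mathcal U$ and $B$ is a $g^2_9$ whose map $f$ has a fibre of length at least 3. The morphism $Y\to\mathcal U$ is proper. It is also surjective. Indeed, $C$ has a pencil $A$ of degree 6, and Berzolari's number for the $g^4_{12}$ given by $K_C-A$ is 40, so we can take $B=A+T$ as above. We will prove that $\lev Y\le3$.

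On the closed locus where $f$ is not birational, $C$ is a triple cover of a plane cubic. The cubic is smooth, since $C$ is not trigonal. Such a cover is given by a bundle $\mathcal E$ of rank 2 and a section of $\Sym^3\mathcal E\otimes\det\mathcal E^{-1}$ \cite{Mi}. The cubic has one modulus, and by Atiyah's classification $\mathcal E$ has at most two. So this locus has level at most 3 by Lemma~\ref{few}.

The rest of $Y$ is stratified by the lists $\mathbf m$ with $m_1\ge3$. Adjunction gives
\begin{equation}\label{KS}
K_S|_C=\Bigl(3H-\sum(m_i-2)E_i\Bigr)\Big|_C-K_C ,
\end{equation}
of degree $9-\sum m_i(m_i-2)$. By Lemma~\ref{plane} we may disregard the open set where this class is not effective. The degree is negative unless the entries $m_i\ge3$ are $(4)$, $(3)$, $(3,3)$ or $(3,3,3)$. In the case $(4)$ the degree is 1. The class is then not effective, because $3H-2E_1$ has no base points while $K_C+p$ has one.

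We are left with $t\in\{1,2,3\}$ triple points. Let $\pi\colon X\to\Pp^2$ be their blow-up and put $L=-3K_X$. The strict transform $\bar C\in|L|$ is integral, so $-K_X$ is nef and big. The singularities of $\bar C$ have the form $y^2=x^j$. Its conductor is therefore a curvilinear scheme $Z$ of length $18-3t$, and $\bar C\in|I_Z^2\otimes L|$. By \eqref{h1} and \eqref{KS},
\begin{equation}\label{h1Z}
h^1(I_Z^2\otimes L)=h^0(C,-K_X|_C-K_C).
\end{equation}

Let $\mathcal P_t$ be the variety of triples $(X,Z,\bar C)$ obtained in this way. It arises from $\widetilde\N(\mathbf m)$ by restricting to $\mathcal U$ and forgetting the order of the double points. So, modulo $\PGL_3$, it maps properly onto our stratum. It is open in the variety of all triples with $Z$ curvilinear and $\bar C\in|I_Z^2\otimes L|$. The open condition is that the residual divisor of $\bar C$ on the blow-up of $Z$ be a smooth connected curve in $\mathcal U$.

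\begin{lemma}\label{jump}
Suppose that \eqref{h1Z} is non-zero. If $t=3$, then $K_C\sim-K_X|_C$. If $t=2$, then, after possibly reordering the triple points, $K_C\sim(-K_X-R)|_C$, where $R$ is one of the $(-1)$-curves $H-E_1-E_2$ and $E_2$.
\end{lemma}

\begin{proof}
For $t=3$ the class in \eqref{h1Z} has degree 0. For $t=2$ it is represented by an effective divisor $D$ of degree 3. With $Q=2H-E_1-E_2$, this means that $Q|_C-D\sim K_C-B$.

Suppose that $h^0(Q|_C)\ge5$. Then $h^0(B-D)=h^1(Q|_C)\ge2$. So $D$ is the fibre of $f$ over a triple point, and $D=E_i|_C$. We may take $i=2$, since $E_1|_C=E_2|_C$ when the points are infinitely near.

Otherwise $H^0(C,Q|_C)=H^0(X,Q)$. As $h^0(K_C-B)=3$, the divisor $D$ lies in a fibre of the map from $C$ to the quadric defined by $|Q|$. Near $\bar C$, the map from $X$ to this quadric contracts only $R=H-E_1-E_2$. Since $\bar C$ has no triple points, $D=R|_C$.
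\end{proof}

Consider the closed subsets of $\mathcal P_t$ on which $K_C\sim N|_C$, where
\begin{equation}\label{cases}
N=2H\ \ (t=1),\qquad N=-K_X-R\ \ (t=2),\qquad N=-K_X\ \ (t=3).
\end{equation}
We call them the \emph{subcanonical loci}. To finish the proof of Theorem~\ref{ten}, it remains to bound the level of these loci and of the rest of $\mathcal P_1$. This is done in the next two subsections.

\subsection{The subcanonical loci}

\begin{proposition}
The subcanonical loci have level at most $2$.
\end{proposition}

\begin{proof}
In each case of \eqref{cases} we have $N\cdot L=18$ and $H^1(X,N)=0$. For $t=2$ the vanishing holds because $|-K_X|$ has no base points, and so restricts onto $|\Oo_R(1)|$. By adjunction, a trivialization of $K_C-N|_C$ lifts to the equation $\gamma$ of a unique curve $\Gamma\in|-2K_X-N|$ containing $Z$. The curve $\Gamma$ may be non-reduced. Conversely, the existence of such a $\Gamma$ forces $K_C\sim N|_C$.

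The equation $\gamma$ generates $I_Z\Oo_C$, so at each point of $Z$ it is one of two generators of $I_Z$. Thus $Z$ is a Cartier divisor on $\Gamma$. Since $L\cdot\Gamma=2\deg Z$, we get $\bar C|_\Gamma=2Z$. In particular $L$ has even degree on every component of $\Gamma$, and $\Gamma$ contains no $(-1)$-curve.

Let $T$ be the space of all $(X,\Gamma,Z)$ in which $\Gamma\in|-2K_X-N|$ and $Z$ is an effective Cartier divisor on $\Gamma$ with $2Z\sim L|_\Gamma$. On $T$ the sequence
$$0\to I_Z(L-\Gamma)\to I_Z^2\otimes L\to\Oo_\Gamma\to0$$
shows that $h^1(I_Z^2\otimes L)\ge p_a(\Gamma)$, which is $2,1,1$ for $t=1,2,3$. For our curves equality holds, by \eqref{h1Z}, because $C$ has no $g^2_6$ and no $g^1_3$. So the subcanonical locus is open in a projective bundle over an open subset of $T$. It suffices to bound the level of an open subset of $T$ that contains its image.

\emph{The case $t=2$.} Here $\Gamma\cdot R=0$, so $\Gamma$ is disjoint from $R$. Contract $R$ to a point $y$ of a surface $X'\in\{\Sigma_0,\Sigma_1,\Sigma_2\}$, and stratify by $X'$. Then $\Gamma\in|-K_{X'}|$ and $2Z\sim-3K_{X'}|_\Gamma$, while $y$ varies in an open subset of $X'$. A pair $(X',\Gamma)$ amounts to a plane cubic with a point on it, or to a pencil of quadric surfaces with a chosen member. These have at most two moduli, and there are finitely many choices for $\Oo_\Gamma(Z)$. The divisors $Z$ are given by an open subset of the family of vector spaces $H^0(\Oo_\Gamma(Z))$. Lemma~\ref{few} gives level at most 2.

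\emph{The case $t=3$.} We forget the order of the triple points, and replace $X$ by the blow-up of the curvilinear scheme $D$ of length 3 that they define. This only contracts $(-2)$-curves disjoint from $\bar C$, and does not affect the argument above. As $\Gamma$ contains no exceptional curve, it maps isomorphically to a plane cubic on which $D$ is a Cartier divisor. We therefore have to consider plane cubics with effective Cartier divisors $D$ and $Z$ such that $3D+2Z\sim9H$. The cubic has at most one modulus, $\Oo(D)$ has one, and there are then finitely many choices for $\Oo(Z)$. Again Lemma~\ref{few} gives level at most 2.

\emph{The case $t=1$.} Fix the triple point $x$, with exceptional curve $E$. Then $\Gamma\in|4H-2E|$, and $\vartheta=\Oo_\Gamma(5H-2E-Z)$ is a square root of $\omega_\Gamma=\Oo_\Gamma(H-E)$. We have an exact sequence
$$0\to\Oo_X(H)\to I_Z(5H-2E)\to\vartheta\to0,$$
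and $h^0(I_Z(5H-2E))=h^0(K_C-B)=3$. So $\vartheta$ has no cohomology. It follows that $H^1(\Oo_\Gamma(Z))=H^1(\vartheta(4H-E))=0$, so that the spaces $H^0(\Oo_\Gamma(Z))$ form a vector bundle. It remains to consider the stack of $(\Gamma,\vartheta,\vartheta^2\cong\omega_\Gamma)$ with $E\not\subset\Gamma$ and $H^0(\vartheta)=0$.

The sheaf $\pi_*\vartheta$ has no cohomology and carries a symmetric self-duality. So it has a resolution
$$0\to\Oo(-2)^4\xrightarrow{\ M\ }\Oo(-1)^4\to\pi_*\vartheta\to0$$
with $M$ symmetric, unique up to $\GL_4$ \cite[Theorem B]{Be}. As $E\cdot\Gamma=2$, the matrix $M(x)$ has rank 2. Conversely, let $M$ be symmetric with $M(x)$ of rank 2. Near $x$ it reduces to a $2\times2$ matrix vanishing at $x$. Dividing this matrix by an equation of $E$ gives a matrix on $X$. Under the open conditions that its determinant does not vanish on all of $E$, and that its cokernel is invertible on the determinantal curve, we recover $(\Gamma,\vartheta)$. So our stack is the quotient by $\GL_4$ of an open subset of $\{M:\operatorname{rk}M(x)=2\}$. This set is the product of a vector space and a homogeneous space, and has level 0.
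\end{proof}

\subsection{Nonics with one triple point}

\begin{proposition}
The open subset of $\mathcal P_1$ on which $K_C\not\sim2B$ has level at most $3$.
\end{proposition}

\begin{proof}
\emph{Step 1: the adjoint ideal.} Let $x$ be the triple point and $I=\pi_*I_Z(-2E)$ the conductor of the plane curve, of colength 18. We have $h^0(I(4))=h^0(K_C-2B)=0$ and $h^0(I(5))=h^0(K_C-B)=3$. Hence $h^1(I(5))=0$, and the minimal resolution has the form
\begin{equation}\label{HB}
0\to\Oo(-7)^3\oplus\Oo(-6)^s\to\Oo(-5)^3\oplus\Oo(-6)^{s+1}\to I\to0 .
\end{equation}

We claim that $s\le1$. Otherwise the three quintics are proportional to the minors of a $3\times2$ matrix of linear forms. So $|K_C-B|$ is the moving part of the series cut by a net of lines, or by a net of conics without fixed component. The first would give $K_C\sim2B$. In the second case the base divisor on $C$ has degree 9. But the net has either at most three simple base points, possibly infinitely near, or one double base point. These give degree at most $3+2+2$ and $2\cdot3$, respectively. This proves the claim.

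Fix $s$. Choosing a resolution \eqref{HB} and an equation of $\bar C$ amounts to passing to frame bundles and affine bundles, so it does not change the level. Put $\A_0=\Oo^3\oplus\Oo(-1)^s$. The rows of the matrix in \eqref{HB} are sections
$$q_1,q_2,q_3\in H^0(\A_0(2)),\qquad l_0,\dots,l_s\in H^0(\Oo(1)^3)\subset H^0(\A_0(1)).$$

The ideal $I$ is complete and has order 2 at $x$. It therefore needs exactly three generators there, and $I\Oo_X=I_Z(-2E)$ \cite[Chapter 14]{HS}. So the values of the rows at $x$ span a subspace $\Pi\subset\A_0|_x$ of codimension 2. Let $\A\subset\pi^*\A_0$ be the sheaf of sections whose restriction to $E$ lies in $\Pi$. It is isomorphic to one of
$$\Oo\oplus\Oo(-E)^2,\qquad\Oo\oplus\Oo(-E)^2\oplus\Oo(-H),\qquad\Oo^2\oplus\Oo(-E)\oplus\Oo(-H-E),$$
and we stratify accordingly. Note that $H^0(\A)=\Pi_0:=\Pi\cap\C^3$. The rows are sections of $\A(2H)$ and $\A(H)$. By the Hilbert--Burch theorem they give a resolution $0\to F_1\to F_0\to I_Z\to0$ on $X$, with
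$$F_1=\A^\vee(-7H+2E),\qquad F_0=\Oo(-5H+2E)^3\oplus\Oo(-6H+2E)^{s+1}.$$
Conversely, twisting such a resolution by $-2E$ and pushing forward gives back \eqref{HB}.

\emph{Step 2: the equation of the curve.} As $Z$ is a local complete intersection, the complex $\Lambda^2F_1\to F_1\otimes F_0\to\Sym^2F_0$ resolves $I_Z^2$. We tensor it with $L$.

The bundle $\Sym^2F_0\otimes L$ is a sum of line bundles $\Oo(-jH+E)$ with $j=1,2,3$. So it has no $H^0$ and no $H^1$. The bundle $F_1\otimes F_0\otimes L$ is Serre dual to $\A^3\oplus\A(H)^{s+1}$. The bundle $\Lambda^2F_1\otimes L$ is Serre dual to $(\Lambda^2\A)(2H)$. The latter is a sum of line bundles $\Oo(iH-jE)$ with $i\in\{1,2\}$ and $0\le j\le2$, so it has no $H^1$.

The hypercohomology spectral sequence now shows that $H^0(I_Z^2\otimes L)$ is an extension, with kernel $H^1(F_1\otimes F_0\otimes L)$, of the space of linear forms $b$ on $H^0((\Lambda^2\A)(2H))$ such that
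\begin{equation}\label{bilinear}
b\bigl(l_j\wedge H^0(\A(H))\bigr)=0,\qquad b(q_i\wedge\Pi_0)=0\qquad\text{for all }i,j .
\end{equation}
The terms of the complex do not depend on $l$ and $q$, so this holds in families over any base. Hence our space is open in an affine bundle over an open subset of the variety $W$ of all $(x,\Pi,l,q,b)$ satisfying \eqref{bilinear}.

We may impose two open conditions on $l$ in the definition of $W$. First, $l$ has generic rank $s+1$, since the quintic generators are non-zero. Second, if $s=1$, its entries have no common factor, since such a factor would divide all the maximal minors in \eqref{HB}.

\emph{Step 3: choosing $b$ before $q$.} Let
$$\Xi=\{\xi\in\Pi_0:\ b(\xi\wedge H^0(\A(2H)))=0\},$$
and stratify $W$ by $\dim\Xi$. On a stratum, \eqref{bilinear} imposes exactly $\dim\Pi_0-\dim\Xi$ independent linear conditions on each $q_i$. So the stratum is a vector bundle over the corresponding variety of tuples $(x,\Pi,l,\Xi,b)$. This variety is in turn open in a family of vector spaces over the variety of tuples $(x,\Pi,l,\Xi)$. The family is equivariant for the linear substitutions of $\Pp^2$, for $\Aut\A_0$ and for $\GL_{s+1}$. By Lemma~\ref{few} it suffices to show that these last tuples have at most three moduli.

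The tensor $l$ has format $(s+1)\times3\times3$ with $s\le1$. By Kronecker's classification of matrix pencils it lies in one of finitely many orbits, so we fix it. The unipotent radical of $\Aut\A_0$ fixes $l$ and $\Xi$, and is transitive on the subspaces $\Pi$ with given $\Pi_0$. It remains to count the parameters for $x$ and for $\Xi\subset\Pi_0\subset\C^3$, where $\Pi_0$ contains the rows of $l(x)$ and $\dim\Pi_0\le s+1$.
\begin{itemize}
\item If $l(x)$ has rank $s+1$, then $\Pi_0$ is determined. There are two parameters for $x$ and at most one for $\Xi$.
\item If $l(x)$ has rank $s$, there is at most one parameter for $x$, and there are at most two for $(\Pi_0,\Xi)$.
\item If $s=1$ and $l(x)=0$, then $x$ is determined, and there are at most three parameters for $(\Pi_0,\Xi)$.
\end{itemize}
In every case there are at most three. This proves the proposition, and with it Theorem~\ref{ten}.
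\end{proof}

\end{document}
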